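\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}

\def\RR{\mathbb{R}}
\def\LL{\mathrm{L}}
\def\WW{\mathrm{W}}
\def\XX{\mathrm{X}}
\def\DD{\mathcal{D}}
\def\ba{\mathbf{a}}
\def\dd{\,\mathrm{d}}
\def\Ccinfty{C_c^{\infty}}
\def\loc{\mathrm{loc}}
\newcommand{\ggrad}{\nabla_{\ba}}
\DeclareMathOperator{\Div}{div}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Sharp $\LL^p$ estimates for parabolic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
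\maketitle

\begin{abstract}
Let $K>1$ and let $\sigma(t,x)$ be a measurable function with $K^{-1}\leq\sigma\leq K$. We prove that, in every space dimension, the Cauchy problem for $\partial_t u-\sigma\Delta u=f$ is well posed in the parabolic Sobolev space over $\LL^p$ whenever
$$ \frac{2K}{K+1}<p<\frac{2K}{K-1}, $$
and that this interval is exact. The same interval governs gradient estimates for parabolic systems in divergence form. Their weak solutions have gradients locally in weak $\LL^{2K/(K-1)}$, which is the parabolic counterpart of Astala's theorem. We also find the optimal exponent in the Alexandrov maximum principle in one space dimension, and the best constant in the maximal $\LL^p$ regularity estimate for the heat equation. The proofs treat $(\partial_t u,D^2u)$ as a gradient of mixed smoothness and show that Burkholder's integrand is quasiconvex at the origin in the corresponding sense.
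\end{abstract}

\section{Introduction}
Energy estimates give an $\LL^2$ theory for many linear equations whose coefficients are only bounded and measurable. Since the work of Meyers \cite{Meyers63} it has been known that such a theory persists for exponents close to $2$ and fails for exponents far from $2$, and it is a basic problem to locate the transition. For elliptic equations in the plane the answer follows from Astala's area distortion theorem (see \cite{Astala94}, and also \cite{AstalaFaracoSzekelyhidi08}, \cite{AstalaIwaniecSaksman01}, \cite{LeonettiNesi97}). If the coefficient matrix is symmetric with eigenvalues in $[K^{-1},K]$, then the admissible exponents are those strictly between
\begin{equation}\label{eqCritical}
p_-:=\frac{2K}{K+1} \qquad\text{and}\qquad p_+:=\frac{2K}{K-1}.
\end{equation}

In this paper we solve the same problem for the parabolic equations
\begin{equation}\label{eqIntro}
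\partial_t u-\sigma\Delta u=f \qquad\text{and}\qquad \partial_t u-\Div(A\nabla u)=\Div G,
\end{equation}
with coefficients that are measurable in $(t,x)\in\RR\times\RR^d$. Here $K^{-1}\leq\sigma\leq K$, and in the model case $A$ is symmetric with eigenvalues in the same range. General bounds $\lambda\leq\sigma\leq\Lambda$ reduce to these, with $K=\sqrt{\Lambda/\lambda}$, by rescaling time. Estimates for $p$ near $2$ are classical, and come from reverse H\"older inequalities or from interpolation and perturbation (see \cite{AuscherBortzEgertSaari19}, \cite{GiaquintaStruwe82}, and the survey \cite{Dong20}). For the first equation they underlie the duality method for reaction-diffusion systems (see \cite{CanizoDesvillettesFellner14}).

The question is already substantial for $d=1$, where \eqref{eqIntro} covers all scalar equations without lower order terms. Krylov showed in \cite{Krylov16} that Sobolev solvability can then fail for $p<3/2$ and for $p>3$. The work closest to ours is the recent paper \cite{DongLi26} of Dong and Li, on Sobolev estimates and the Alexandrov maximum principle for the one-dimensional equation. To our knowledge the positive results obtained so far do not reach the counterexamples, and the exact interval has not been identified for any $K>1$ in any dimension. Astala's proof relies on holomorphic motions, for which no parabolic substitute is known.

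Our main results are as follows. In Theorem \ref{thmNondivergence} we prove that the Cauchy problem for the first equation in \eqref{eqIntro} is uniquely solvable for all $p\in(p_-,p_+)$, with an explicit estimate that does not depend on the dimension, and that a single coefficient $\sigma$ violates the estimate for every other $p$. Theorem \ref{thmDivergence} gives the same interval for systems in divergence form. In Theorem \ref{thmHigherIntegrability} we show that weak solutions of $\partial_tu=\Div(A\nabla u)$ satisfy
$$ \nabla u\in \LL^{p_+,\infty}_{\loc}, $$
and that $\LL^{p_+}_{\loc}$ is false in general. In Theorem \ref{thmAlexandrov} we prove that for $d=1$ the Alexandrov maximum principle holds in $\LL^p$ if, and only if, $p>\max\{3/2,p_-\}$. Finally, in Theorem \ref{thmBestConstant}, we show that the best constant in the maximal regularity estimate for real-valued functions,
\begin{equation}\label{eqIntroMaxReg}
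\|\Delta u\|_p\leq C\|\partial_t u-\Delta u\|_p,
\end{equation}
is in every dimension the constant found by Choi \cite{Choi92} for martingale transforms. Dimension-free bounds in \eqref{eqIntroMaxReg} go back to Lamberton \cite{Lamberton87}. Sharp constants of this kind are known for second order Riesz transforms (see \cite{BanuelosOsekowski12}, \cite{GeissMontgomerySmithSaksman10}, \cite{NazarovVolberg04}). The methods of those papers concern even Fourier multipliers, and the multiplier in \eqref{eqIntroMaxReg} is not even.

Our point of view is taken from Prosinski's calculus of variations in spaces of mixed smoothness \cite{Prosinski21}, which develops a notion of quasiconvexity first used by Kazaniecki, Stolyarov, and Wojciechowski in \cite{KazanieckiStolyarovWojciechowski17}. For $\ba:=(1,2,\ldots,2)$ the $\ba$-gradient of $u$ is $\ggrad u=(\partial_t u,D^2u)$. All its entries scale alike under the dilations $(t,x)\mapsto(r^2t,rx)$, and all other derivatives that arise from a cut-off are of lower order. An integrand $F$ is called $\ba$-quasiconvex at $Y$ if
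$$ \int_Q F(Y+\ggrad\phi)\dd t\dd x\geq |Q|F(Y)\quad\text{for all }\phi\in\Ccinfty(Q), $$
where $Q$ is a cube. It is shown in \cite{Prosinski21} that coercivity of a functional amounts to $\ba$-quasiconvexity of a modified integrand at a single point. We use this principle quantitatively. Our estimates all follow from Theorem \ref{thmBurkholder}, by which Burkholder's integrand, composed with suitable linear functions of $\ggrad u$, is $\ba$-quasiconvex at the origin. They are sharp because oscillations in $t$ and oscillations in $x$ can be superposed in any order, so that $(\partial_tu,\Delta u)$ generates every laminate with horizontal and vertical splittings.

Several ingredients come from elsewhere. The two auxiliary integrands of Section \ref{sectionQuasiconvexity}, and the formulae that produce Burkholder's integrand from them, are found in the work of Burkholder \cite{Burkholder91}, \v{S}ver\'ak \cite{Sverak90}, and Baernstein and Montgomery-Smith \cite{BaernsteinMontgomerySmith99}. The idea of replacing the Calder\'on-Zygmund decomposition by an obstacle problem, or partial balayage (see \cite{GustafssonSakai94}), was used by Ouyang, Spector, and Stockdale in \cite{OuyangSpectorStockdale26} to obtain a weak type bound for Riesz transforms. We need a parabolic, vector-valued version of it. For ordinary gradients, quasiconvexity properties of Burkholder's integrand were proven in \cite{AstalaIwaniecPrauseSaksman12} and, on symmetric matrices, by Guerra in \cite{Guerra26}. Our estimates contain their stationary counterparts, among them the bound conjectured by Iwaniec in \cite{Iwaniec82} for the Beurling-Ahlfors transform (see the end of Section \ref{sectionQuasiconvexity}). That subject is developing quickly, and we claim no priority for the stationary statements or for the stationary form of the argument. Nor do we claim novelty for the counterexamples, which use Faraco's staircase laminates \cite{Faraco03} and should be compared with \cite{DongLi26}. The contribution of this paper is the set of parabolic estimates that match them.

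We do not treat lateral boundary conditions, or non-divergence equations with matrix coefficients when $d\geq2$. We also leave open whether every separately convex function of $(\partial_tu,\Delta u)$ is $\ba$-quasiconvex.

\section{Parabolic Sobolev spaces}
In this section we fix notation, recall the classical facts about the heat operator that we need, and introduce the class of operators to which our main inequality applies.

\subsection{Preliminaries}
Fix $d\geq1$ and $T\in(0,\infty)$, and let $\Omega_T:=(0,T)\times\RR^d$. Integrals and norms are taken over $\Omega_T$ unless another domain is indicated. The operators $\nabla$, $\Div$, $D^2$, and $\Delta$ act in $x$ only, and
$$ H:=\partial_t-\Delta,\qquad H^*:=-\partial_t-\Delta. $$
The letters $V$ and $V'$ stand for finite-dimensional real inner product spaces, and $|\ggrad u|^2:=|\partial_tu|^2+\sum_{i,j}|\partial_i\partial_ju|^2$. Exponents $p$ always lie in $(1,\infty)$, and we put $p':=p/(p-1)$ and $p^*:=\max\{p,p'\}$. Time reversal is denoted by $\mathcal{R}u(t,x):=u(T-t,x)$, so that $H^*\mathcal{R}=\mathcal{R}H$.

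\begin{defi}
The space $\WW^{\ba,p}(\Omega_T;V)$ consists of the maps $u$ for which $u$, $\nabla u$, and $\ggrad u$ belong to $\LL^p(\Omega_T)$. We write $\DD(V)$ for the set of restrictions to $\Omega_T$ of maps in $\Ccinfty((0,\infty)\times\RR^d;V)$, and $\XX^p(V)$ for its closure in $\WW^{\ba,p}(\Omega_T;V)$. The target space is omitted when no confusion can arise.
\end{defi}

Thus elements of $\XX^p$ vanish at $t=0$ and are free at $t=T$. Let $\Gamma$ be the heat kernel, extended by zero for $t\leq0$.

\begin{theorem}[see \cite{Krylov08}, \cite{LSU68}]\label{thmHeat}
The operator $H\colon\XX^p\to\LL^p(\Omega_T)$ is an isomorphism. Its inverse is given by $H^{-1}f=\Gamma*f$, where $f$ is extended by zero.
\end{theorem}

In particular $H^{-1}$ does not depend on $p$. Since $\Gamma$ and $\nabla\Gamma$ belong to $\LL^s(\Omega_T)$ for $1\leq s<\frac{d+2}{d+1}$, Young's inequality shows that
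\begin{equation}\label{eqSmoothing}
H^{-1}\text{ and }\nabla H^{-1}\text{ map }\LL^q\text{ to }\LL^r\quad\text{if}\quad 0\leq\frac1q-\frac1r<\frac1{d+2}.
\end{equation}

We say that an equation holds \emph{with zero initial data} if it holds in the sense of distributions on $(-\infty,T)\times\RR^d$ once the solution and the right-hand side are extended by zero. If $u\in\LL^p$ solves $Hu=0$ with zero initial data, then $u=0$. Indeed, $u$ annihilates $H^*\mathcal{R}\DD$, which is dense in $\LL^{p'}$ by Theorem \ref{thmHeat}.

\subsection{Contractive operators}
We consider operators that are linear functions of the $\ba$-gradient, together with their formal adjoints,
$$ Pu=P_0\partial_tu+\sum_{i,j}P_{ij}\partial_i\partial_ju,\qquad P^*v=-P_0^{\top}\partial_tv+\sum_{i,j}P_{ij}^{\top}\partial_i\partial_jv, $$
where $P_0,P_{ij}\colon V\to V'$ are constant linear maps.

\begin{defi}
We call $P$ contractive if $\|Pu\|_2\leq\|Hu\|_2$ for all $u\in\XX^2(V)$.
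\end{defi}

\begin{lemma}\label{lemmaExamples}
The operators $\ggrad$ and $\partial_t+\Delta$ are contractive. So is the operator $H+2\nabla\Div$ on $V=\RR^{n\times d}$, where the divergence is taken row by row.
\end{lemma}
\begin{proof}
By density it suffices to consider $u\in\DD$. Integration by parts gives
$$ \int\partial_tu\cdot\Delta u=-\frac12\int_{\RR^d}|\nabla u(T,x)|^2\dd x\leq0\qquad\text{and}\qquad\|D^2u\|_2=\|\Delta u\|_2. $$
Hence $\|\partial_tu+\Delta u\|_2^2\leq\|\ggrad u\|_2^2\leq\|Hu\|_2^2$. For the third operator put $w:=\Div u$. Then
$$ \int Hu\cdot\nabla w=-\int Hw\cdot w=-\frac12\int_{\RR^d}|w(T,x)|^2\dd x-\|\nabla w\|_2^2, $$
and expanding the square yields $\|Hu+2\nabla w\|_2^2\leq\|Hu\|_2^2$.
\end{proof}

\begin{lemma}\label{lemmaAdjoint}
If $u\in\XX^p(V)$ and $v\in\mathcal{R}\XX^{p'}(V')$, then
\begin{equation}\label{eqAdjoint}
\int Pu\cdot H^*v=\int Hu\cdot P^*v.
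\end{equation}
If $P$ is contractive, then $\|P^*v\|_2\leq\|H^*v\|_2$ for all $v\in\mathcal{R}\XX^2(V')$.
\end{lemma}
\begin{proof}
Let $u\in\DD$ and $v\in\mathcal{R}\DD$. Then $u$ vanishes near $t=0$ and $v$ vanishes near $t=T$, so both sides of \eqref{eqAdjoint} equal $\int HPu\cdot v$. The general case follows by density. For the second assertion take $u:=H^{-1}P^*v$. Then \eqref{eqAdjoint} gives $\|P^*v\|_2^2\leq\|Pu\|_2\|H^*v\|_2\leq\|P^*v\|_2\|H^*v\|_2$.
\end{proof}

\section{Quasiconvexity}\label{sectionQuasiconvexity}
The aim of this section is to pass from the $\LL^2$ inequality that defines a contractive operator to an $\LL^p$ inequality with constant $p^*-1$. We first construct a decomposition, then apply it to two integrands of weak type, and finally integrate over the truncation level.

\subsection{Decomposition}
The following lemma splits a function into a bounded part $g$ and a remainder $Hv$. Unlike in the Calder\'on-Zygmund decomposition, the whole $\ba$-gradient of $v$ vanishes outside the exceptional set. As explained in the introduction, the idea is that of \cite{OuyangSpectorStockdale26}.

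\begin{lemma}\label{lemmaDecomposition}
Let $f\in\LL^2(\Omega_T;V)$. There exist $v\in\XX^2(V)$, $g\in\LL^2(\Omega_T;V)$, and a set $E\subset\Omega_T$ of finite measure such that $f=g+Hv$ and

i) $|g|\leq1$ almost everywhere, and $|g|=1$ almost everywhere in $E$;

ii) $\ggrad v=0$ almost everywhere outside $E$;

iii) $\int_E Hv\cdot g\geq0$.

\noindent The same holds with $H^*$ and $\mathcal{R}\XX^2$ in place of $H$ and $\XX^2$.
\end{lemma}
\begin{proof}
For $\epsilon>0$ and $\zeta\in V$ let
$$ j_\epsilon(\zeta):=\sqrt{|\zeta|^2+\epsilon^2}-\epsilon,\qquad \beta_\epsilon(\zeta):=Dj_\epsilon(\zeta)=\frac{\zeta}{\sqrt{|\zeta|^2+\epsilon^2}}. $$
The function $j_\epsilon$ is convex and non-negative. The map $\beta_\epsilon$ vanishes at $0$ and is Lipschitz with constant $1/\epsilon$. For $w\in\DD$ we have
$$ \int Hw\cdot\beta_\epsilon(w)=\int_{\RR^d}j_\epsilon(w(T,x))\dd x+\sum_{i=1}^d\int D^2j_\epsilon(w)[\partial_iw,\partial_iw]. $$
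By density it follows that
\begin{equation}\label{eqKato}
\int Hw\cdot\beta_\epsilon(w)\geq0\quad\text{for all }w\in\XX^2.
\end{equation}

Equip $\LL^2(\Omega_T)$ with the equivalent norm $\|e^{-2t/\epsilon}w\|_2$. Since the heat semigroup is contractive on $\LL^2(\RR^d)$, the operator $H^{-1}$ has norm at most $\epsilon/2$ for this choice. Hence $w\mapsto H^{-1}(f-\beta_\epsilon(w))$ is a strict contraction. Its fixed point $v_\epsilon$ belongs to $\XX^2$ and satisfies
$$ Hv_\epsilon+\beta_\epsilon(v_\epsilon)=f. $$
Squaring and using \eqref{eqKato} we obtain $\|Hv_\epsilon\|_2^2+\|\beta_\epsilon(v_\epsilon)\|_2^2\leq\|f\|_2^2$. Therefore, along a sequence $\epsilon\to0$, we have $v_\epsilon\rightharpoonup v$ in $\XX^2$ and $\beta_\epsilon(v_\epsilon)\rightharpoonup g$ in $\LL^2$. By Rellich's theorem we may also assume that $v_\epsilon\to v$ almost everywhere. In the limit $f=g+Hv$ and $|g|\leq1$.

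Set $E:=\{v\neq0\}$. Almost everywhere in $E$ we have $\beta_\epsilon(v_\epsilon)\to v/|v|$, so $g=v/|v|$ there. This proves i), and shows that $|E|\leq\|g\|_2^2<\infty$.

Recall that the weak gradient of a Sobolev function vanishes almost everywhere on its zero set. Applied to the components of $v\in\WW^{1,2}(\Omega_T)$, this gives $\partial_tv=0$ and $\nabla v=0$ almost everywhere outside $E$. Applied, for almost every $t$, to the components of $\nabla v(t,\cdot)\in\WW^{1,2}(\RR^d)$, it then gives $D^2v=0$ almost everywhere outside $E$. This is ii).

Finally, take $w=v$ in \eqref{eqKato} and let $\epsilon\to0$. The integrand vanishes outside $E$ and is bounded by $|Hv|$, which is integrable over $E$. Dominated convergence yields iii). The last assertion follows by time reversal.
\end{proof}

\subsection{Two integrands of weak type}
For $\xi\in V$ and $\eta\in V'$ we define, following \cite{BaernsteinMontgomerySmith99},
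\begin{align*}
L(\xi,\eta)&:=\begin{cases}|\xi|^2-|\eta|^2&\text{if }|\xi|+|\eta|\leq1,\\ 2|\xi|-1&\text{if }|\xi|+|\eta|>1,\end{cases}\\
M(\xi,\eta)&:=\begin{cases}0&\text{if }|\xi|+|\eta|\leq1,\\ |\xi|^2-(|\eta|-1)^2&\text{if }|\xi|+|\eta|>1.\end{cases}
\end{align*}
Both are bounded in absolute value by $2(|\xi|+|\eta|)^2$. The two expressions defining $L$ differ by $(1-|\xi|)^2-|\eta|^2$. Checking the sign of this difference in each region, and likewise the sign of $|\xi|^2-(1-|\eta|)^2$, we find that
\begin{align}
&L\geq2|\xi|-1\ \text{ everywhere},&&L\geq|\xi|^2-|\eta|^2\ \text{ if }|\xi|\leq1,\label{eqLBounds}\\
&M\geq|\xi|^2-(|\eta|-1)^2\ \text{ everywhere},&&M\geq0\ \text{ if }|\eta|\leq1.\label{eqMBounds}
\end{align}

\begin{proposition}\label{propWeakType}
If $P$ is contractive and $u\in\XX^2(V)$, then
$$ \int L(Hu,Pu)\geq0\qquad\text{and}\qquad\int M(Hu,Pu)\geq0. $$
\end{proposition}
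\begin{proof}
Write $Hu=g+Hv$ as in Lemma \ref{lemmaDecomposition} and put $w:=u-v\in\XX^2$, so that $Hw=g$. By point ii) we have $(Hu,Pu)=(g,Pw)$ outside $E$. Since $|g|\leq1$, the second bound in \eqref{eqLBounds} gives
$$ \int_{\Omega_T\setminus E}L(Hu,Pu)\geq\int_{\Omega_T\setminus E}\left(|g|^2-|Pw|^2\right). $$
By points i) and iii),
$$ \int_E|Hu|\geq\int_E(g+Hv)\cdot g\geq|E|. $$
The first bound in \eqref{eqLBounds} therefore gives
$$ \int_EL(Hu,Pu)\geq2\int_E|Hu|-|E|\geq|E|=\int_E|g|^2. $$
Adding the two estimates we obtain $\int L(Hu,Pu)\geq\|Hw\|_2^2-\|Pw\|_2^2\geq0$.

For the second inequality apply the backward version of Lemma \ref{lemmaDecomposition} to $Pu$. With new $g$, $v$, and $E$ we have $Pu=g+H^*v$, and both $H^*v$ and $P^*v$ vanish outside $E$. By point iii) and Lemma \ref{lemmaAdjoint},
$$ \|H^*v\|_2^2\leq\int Pu\cdot H^*v=\int_EHu\cdot P^*v\leq\|Hu\|_{\LL^2(E)}\|H^*v\|_2, $$
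so that $\|H^*v\|_2\leq\|Hu\|_{\LL^2(E)}$. Outside $E$ we have $|Pu|=|g|\leq1$. In $E$ we have $|g|=1$, and hence $(|Pu|-1)^2\leq|Pu-g|^2=|H^*v|^2$. Now \eqref{eqMBounds} yields
$$ \int M(Hu,Pu)\geq\int_E\left(|Hu|^2-|H^*v|^2\right)\geq0, $$
as claimed.
\end{proof}

\subsection{Burkholder's integrand}
Burkholder's integrand is
$$ B_p(\xi,\eta):=\big((p^*-1)|\xi|-|\eta|\big)\big(|\xi|+|\eta|\big)^{p-1}. $$
It satisfies the elementary pointwise inequality (see \cite{Burkholder91})
\begin{equation}\label{eqMajorisation}
(p^*-1)^p|\xi|^p-|\eta|^p\geq p\Big(1-\frac1{p^*}\Big)^{p-1}B_p(\xi,\eta).
\end{equation}

\begin{theorem}\label{thmBurkholder}
Let $P$ be contractive and $p\in(1,\infty)$. Then every $u\in\XX^p(V)$ satisfies
$$ \int B_p(Hu,Pu)\geq0\qquad\text{and}\qquad\|Pu\|_p\leq(p^*-1)\|Hu\|_p. $$
In particular, the integrand $\ggrad u\mapsto B_p(Hu,Pu)$ is $\ba$-quasiconvex at the origin.
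\end{theorem}
\begin{proof}
By \eqref{eqMajorisation} it is enough to prove the first inequality, and by continuity we may assume that $u\in\DD$. For $p=2$ it is the definition of a contractive operator.

Write $\rho:=|\xi|+|\eta|$. If $p<2$, then splitting the integral at $s=\rho$ gives
\begin{align*}
\int_0^\infty s^{p-1}L\Big(\frac\xi s,\frac\eta s\Big)\dd s&=\frac{2|\xi|\rho^{p-1}}{p-1}-\frac{\rho^p}{p}+\frac{(|\xi|-|\eta|)\rho^{p-1}}{2-p}\\
&=\frac{2}{p(2-p)}B_p(\xi,\eta).
\end{align*}
If $p>2$, we use the identity
\begin{equation}\label{eqScaledM}
s^2M\Big(\frac\xi s,\frac\eta s\Big)=(\rho-s)_+\big(s+|\xi|-|\eta|\big)
\end{equation}
to obtain
\begin{align*}
\int_0^\infty s^{p-1}M\Big(\frac\xi s,\frac\eta s\Big)\dd s&=\frac{\rho^p}{p(p-1)}+\frac{(|\xi|-|\eta|)\rho^{p-1}}{(p-1)(p-2)}\\
&=\frac{2}{p(p-1)(p-2)}B_p(\xi,\eta).
\end{align*}
In both cases the integral of the absolute value is at most $C(p)\rho^p$. We may therefore apply Proposition \ref{propWeakType} to $u/s$, multiply by $s^{p-1}$, and integrate in $s$ using Fubini's theorem.
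\end{proof}

For comparison with the elliptic literature, take $d=2$ and $V=V'=\mathbb{C}$. The operator $P=(\partial_1-i\partial_2)^2$ is contractive, because $\|Pu\|_2=\|\Delta u\|_2$. Testing with $u=\chi(t/T)\psi(x)$, where $\chi\in\Ccinfty(0,1)$ and $\psi\in\Ccinfty(\RR^2)$, and letting $T\to\infty$, we get $\|P\psi\|_{\LL^p(\RR^2)}\leq(p^*-1)\|\Delta\psi\|_{\LL^p(\RR^2)}$. This is the bound for the Beurling-Ahlfors transform mentioned in the introduction. It is not used below.

\section{Laminates}
We now turn to the constructions that show our estimates to be sharp. Throughout this section functions are real-valued, and a point $y=(y_1,y_2)\in\RR^2$ represents a value of $(\partial_tu,\Delta u)$.

\subsection{Realisation by test functions}
\begin{defi}
Let $U\subset\RR^2$ be open. The laminates in $U$ form the smallest class of probability measures that contains $\delta_y$ for every $y\in U$ and has the following property. If $\nu'$ and $\nu''$ are in the class, and their barycentres are joined by a horizontal or vertical segment contained in $U$, then $\theta\nu'+(1-\theta)\nu''$ is in the class for every $\theta\in(0,1)$. When $U=\RR^2$ we simply speak of laminates.
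\end{defi}

The next lemma is the usual lamination construction, carried out with the anisotropic scaling of \cite{KazanieckiStolyarovWojciechowski17} and \cite{Prosinski21}.

\begin{lemma}\label{lemmaRealisation}
Let $\nu$ be a laminate in $U$ with barycentre $y$, let $\Omega\subset\RR^{1+d}$ be a non-empty bounded open set, and let $\epsilon\in(0,1)$. There exists $\phi\in\Ccinfty(\Omega)$ such that the field $y+(\partial_t\phi,\Delta\phi)$ takes values in $U$ and, for every atom $\bar y$ of $\nu$, equals $\bar y$ on an open subset of $\Omega$ of measure at least $(1-\epsilon)\nu(\{\bar y\})|\Omega|$.
\end{lemma}
\begin{proof}
We argue by induction on the construction of $\nu$. For a Dirac mass take $\phi=0$. Let $\nu=\theta\nu'+(1-\theta)\nu''$ be as in the definition, and let $y'$ and $y''$ be the two barycentres.

Mollifying a step function, we find a smooth $1$-periodic function $h$ with mean zero and values in $[-\theta,1-\theta]$, which equals $1-\theta$ and $-\theta$ on open intervals whose lengths are as close as we wish to $\theta$ and $1-\theta$ respectively. Let $h_1$ and $h_2$ be periodic with $h_1'=h_2''=h$. Choose $\chi\in\Ccinfty(\Omega;[0,1])$ equal to $1$ on an open set of nearly full measure in $\Omega$, and put
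$$ \phi_0:=\begin{cases}\ell\chi\,j^{-1}h_1(jt)&\text{if }y'-y''=(\ell,0),\\ \ell\chi\,j^{-2}h_2(jx_1)&\text{if }y'-y''=(0,\ell).\end{cases} $$
Writing $s$ for $t$ in the first case and for $x_1$ in the second, we have
$$ y+(\partial_t\phi_0,\Delta\phi_0)=y+\chi\,h(js)(y'-y'')+O(1/j) $$
uniformly, and the error vanishes in the interior of $\{\chi=1\}$. The main term lies on the segment $[y',y'']\subset U$. For large $j$ the field therefore takes values in $U$. It equals $y'$ and $y''$ on disjoint open sets $\Omega'$ and $\Omega''$, whose measures can be made larger than $(1-\epsilon/2)\theta|\Omega|$ and $(1-\epsilon/2)(1-\theta)|\Omega|$. It remains to add to $\phi_0$ the functions given by the induction hypothesis, with $\epsilon/2$, for $\nu'$ in $\Omega'$ and for $\nu''$ in $\Omega''$.
\end{proof}

\subsection{A staircase}
From now on $K>1$ is fixed, $p_\pm$ are given by \eqref{eqCritical}, and
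$$ k:=\frac{K-1}{K+1},\qquad\text{so that}\qquad p_-=1+k,\quad p_+=1+\frac1k=(p_-)'. $$
The laminate in the following proof is of the type introduced in \cite{Faraco03}.

\begin{proposition}\label{propStaircase}
For every non-empty bounded open set $\Omega\subset\RR^{1+d}$ and every $N>0$ there exists $\phi\in\Ccinfty(\Omega)$ such that
$$ 1+\Delta\phi>0,\qquad K^{-1}<\frac{1+\partial_t\phi}{1+\Delta\phi}<K,\qquad\|\Delta\phi\|_{\LL^{p_+}(\Omega)}\geq N. $$
\end{proposition}
\begin{proof}
Let $U:=\{y\colon y_2>0,\ K^{-1}y_2<y_1<Ky_2\}$, which is an open convex cone. By Lemma \ref{lemmaRealisation} it suffices to find laminates $\nu$ in $U$, with barycentre $(1,1)$, for which $\int y_2^{p_+}\dd\nu$ is arbitrarily large.

Let $1<\lambda<\kappa<K$. Split $(1,1)$ horizontally into $(1/\kappa,1)$ and $(\lambda,1)$. Then split $(\lambda,1)$ vertically into $(\lambda,\lambda/\kappa)$ and $(\lambda,\lambda)$. The atom $(1/\kappa,1)$ receives mass $\frac{\lambda-1}{\lambda-1/\kappa}\geq1-\lambda^{-1}$, and the atom $(\lambda,\lambda)$ receives mass
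$$ \omega:=\frac{1-1/\kappa}{\lambda-1/\kappa}\cdot\frac{1-\lambda/\kappa}{\lambda-\lambda/\kappa}=\frac{\kappa-\lambda}{\lambda(\kappa\lambda-1)}. $$
Repeat the construction, dilated by $\lambda$, at the atom $(\lambda,\lambda)$, and so on. After $J$ rounds we have a laminate $\nu$ in $U$ with
$$ \int y_2^{p_+}\dd\nu\geq(1-\lambda^{-1})\sum_{j=0}^{J-1}(\omega\lambda^{p_+})^j. $$
As $\lambda\to1$ we have $\log\omega/\log\lambda\to-q$, where $q:=2\kappa/(\kappa-1)$. Thus, if we fix $\ell>0$, take $\lambda=e^{\ell/J}$, and let $J\to\infty$, the right-hand side converges to $\int_0^\ell e^{(p_+-q)s}\dd s$. This tends to $\ell$ as $\kappa\to K$, and $\ell$ is arbitrary.
\end{proof}

\section{Best constants}
We can now compare the upper bounds of Section \ref{sectionQuasiconvexity} with the lower bounds coming from laminates. It turns out that they agree for every even homogeneous function of $(\partial_tu,\Delta u)$. In this section we call $F\colon\RR^2\to\RR$ \emph{$p$-homogeneous} if $F(sy)=|s|^pF(y)$ for all $s\in\RR$ and $y\in\RR^2$.

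\subsection{Homogeneous integrands}
The following lemma says that, up to a dilation of one variable, Burkholder's integrand is the smallest of its kind. For a related extremality result see \cite{Guerra19}.

\begin{lemma}\label{lemmaMinorant}
Let $R\colon\RR^2\to\RR$ be $p$-homogeneous and convex in each variable, with $R(1,0)>0$ and $R(0,1)>0$. Then there exist $c\geq0$ and $\kappa\neq0$ such that
$$ R(y)\geq cB_p(y_1-\kappa y_2,\,y_1+\kappa y_2)\quad\text{for all }y\in\RR^2. $$
\end{lemma}
\begin{proof}
Put $m:=\max\{|y_1|,|y_2|\}$ and
$$ \Psi(y):=m^{p-2}\Big(y_1y_2-\Big(1-\frac2p\Big)m^2\Big). $$
Using $|y_1\pm y_2|=m\pm y_1y_2/m$ and $1-2/p^*=|1-2/p|$ we compute
\begin{equation}\label{eqPsi}
\begin{aligned}
B_p(y_1-y_2,y_1+y_2)&=-2^{p-1}p^*\,\Psi(y)&&\text{if }p\geq2,\\
B_p(y_1+y_2,y_1-y_2)&=2^{p-1}p^*\,\Psi(y)&&\text{if }p<2.
\end{aligned}
\end{equation}
The statement of the lemma is unchanged when $y_2$ is multiplied by a non-zero constant. If $R\geq0$ we take $c=0$. Otherwise $R(1,b)<0$ for some $b\neq0$, and we may assume that $b>0$ if $p\geq2$ and that $b<0$ if $p<2$. In the latter case convexity and $R(1,0)>0$ imply that $R(1,s)>0$ for all $s\geq0$.

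The function $s\mapsto s^{-p/2}R(1,s)=s^{p/2}R(1/s,1)$ is continuous on $(0,\infty)$ and tends to $+\infty$ at both ends. After a positive dilation of $y_2$ we may assume that it attains its minimum $\gamma$ at $s=1$. By the previous paragraph $\gamma<0$ if $p\geq2$ and $\gamma>0$ if $p<2$.

We now have $R(y)\geq\gamma(y_1y_2)^{p/2}$ in the open positive quadrant, with equality at $(1,1)$. Hence $\gamma p/2$ is a subgradient at $1$ of each of the convex functions $R(1,\cdot)$ and $R(\cdot,1)$. For $|s|\leq1$ this gives
$$ \min\{R(1,s),R(s,1)\}\geq\gamma+\frac{\gamma p}2(s-1)=\frac{\gamma p}2\Psi(1,s)=\frac{\gamma p}2\Psi(s,1). $$
By homogeneity $R\geq\frac{\gamma p}2\Psi$ everywhere, and \eqref{eqPsi} completes the proof.
\end{proof}

\begin{theorem}\label{thmHomogeneous}
Let $F\colon\RR^2\to\RR$ be continuous and $p$-homogeneous. In every dimension $d\geq1$ the following are equivalent:

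a) $\int_{\RR^{1+d}}F(\partial_t\phi,\Delta\phi)\geq0$ for all $\phi\in\Ccinfty(\RR^{1+d};\RR)$;

b) $\int F\dd\nu\geq0$ for every laminate $\nu$ with barycentre $0$.
\end{theorem}
\begin{proof}
Every laminate is a laminate in some bounded open set $U$. Applying a) to the functions from Lemma \ref{lemmaRealisation} and letting $\epsilon\to0$ we obtain b).

Assume b), and let $R(y)$ be the infimum of $\int F\dd\nu$ over all laminates with barycentre $y$. Then $R\leq F$ and $R(0)=0$. By the definition of laminates, $R$ is $p$-homogeneous and convex in each variable, a priori with values in $[-\infty,\infty)$. If $R(y_1,y_2)=-\infty$, then convexity gives first $R(0,y_2)=-\infty$ and then $R(0)=-\infty$. Hence $R$ is finite. It is non-negative on the axes, being even and convex there.

For $\epsilon>0$ we may therefore apply Lemma \ref{lemmaMinorant} to $R+\epsilon(|y_1|^p+|y_2|^p)$, and we get
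$$ F(y)+\epsilon(|y_1|^p+|y_2|^p)\geq cB_p(y_1-\kappa y_2,\,y_1+\kappa y_2) $$
with $c\geq0$ and $\kappa\neq0$. Given $\phi$, put $\psi(t,x):=\phi(t/\kappa,x)$. After a translation $\psi$ is supported in $\Omega_T$ for some $T$, and
$$ \int_{\RR^{1+d}}B_p(\partial_t\phi-\kappa\Delta\phi,\partial_t\phi+\kappa\Delta\phi)=|\kappa|^{p-1}\int B_p(H\psi,\partial_t\psi+\Delta\psi)\geq0 $$
by Lemma \ref{lemmaExamples} and Theorem \ref{thmBurkholder}. Letting $\epsilon\to0$ proves a).
\end{proof}

\subsection{Maximal regularity}
For real numbers $\alpha\neq\beta$ let $C_p(\alpha,\beta)$ be the least constant such that
$$ \Big\|\sum_j\epsilon_jd_j\Big\|_{\LL^p}\leq C_p(\alpha,\beta)\Big\|\sum_jd_j\Big\|_{\LL^p} $$
for all finite real martingale difference sequences $(d_j)$ and all numbers $\epsilon_j\in\{\alpha,\beta\}$. Burkholder proved in \cite{Burkholder84} that $C_p(1,-1)=p^*-1$. The constant $c_p:=C_p(0,1)$ was determined by Choi in \cite{Choi92}, and satisfies
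$$ c_p=\frac p2+\frac12\log\frac{1+e^{-2}}2+O\Big(\frac1p\Big)\quad\text{as }p\to\infty. $$

\begin{theorem}\label{thmBestConstant}
For all $d\geq1$, $T>0$, and $p\in(1,\infty)$ the best constant in
\begin{equation}\label{eqMaxReg}
\|\alpha\,\partial_tu-\beta\Delta u\|_p\leq C\|\partial_tu-\Delta u\|_p,\qquad u\in\XX^p(\RR),
\end{equation}
is $C_p(\alpha,\beta)$. In particular, the operators $\Delta H^{-1}$ and $\partial_tH^{-1}$ have norm $c_p$ on $\LL^p(\Omega_T;\RR)$, and $(\partial_t+\Delta)H^{-1}$ has norm $p^*-1$.
\end{theorem}
\begin{proof}
We use the standard correspondence between martingale transforms and laminates (see \cite{BorosSzekelyhidiVolberg13}, \cite{Burkholder91}). In the definition of $C_p(\alpha,\beta)$ we may assume, by approximation, that the $d_j$ take finitely many values. Multiplying all of them by one independent random sign, we may also assume that the first has mean zero. Put
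$$ y_1:=\sum_{\epsilon_j=\alpha}d_j,\qquad y_2:=-\sum_{\epsilon_j=\beta}d_j, $$
so that $\sum_jd_j=y_1-y_2$ and $\sum_j\epsilon_jd_j=\alpha y_1-\beta y_2$. Each step moves only one coordinate, so the law of $(y_1,y_2)$ is a laminate with barycentre $0$. Every such laminate arises in this way, as one sees by performing horizontal splittings at odd steps and vertical ones at even steps. Thus
$$ F(y):=C^p|y_1-y_2|^p-|\alpha y_1-\beta y_2|^p $$
satisfies b) of Theorem \ref{thmHomogeneous} exactly when $C\geq C_p(\alpha,\beta)$. It follows that $C_p(\alpha,\beta)$ is the best constant in the version of \eqref{eqMaxReg} for test functions on $\RR^{1+d}$.

An anisotropic dilation and a translation move any test function into $\Omega_T$ without changing the ratio of the two sides. Hence no smaller constant works on $\XX^p$. Conversely, let $f\in\Ccinfty(\Omega_T)$ and define $u:=\Gamma*f$ on all of $\RR^{1+d}$. Let $\chi_r(t,x):=\chi(t/r^2,x/r)$, where $\chi$ is a test function equal to $1$ near the origin. Where the derivatives of $\chi_r$ do not vanish we have $u=O(r^{-d})$ and $\nabla u=O(r^{-d-1})$ as $r\to\infty$. Therefore $H(\chi_ru)-f$ is $O(r^{-d-2})$ and is supported in a set of measure $O(r^{d+2})$, so it tends to $0$ in $\LL^p(\RR^{1+d})$. Applying the inequality to $\chi_ru$ and using Fatou's lemma we obtain \eqref{eqMaxReg} for $u$, with $C=C_p(\alpha,\beta)$. Such functions are dense in $\XX^p$ by Theorem \ref{thmHeat}.
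\end{proof}

\section{Measurable coefficients}
We are now in a position to treat the equations \eqref{eqIntro}. As in the theory of the Beltrami equation and of its relatives in higher dimensions (see \cite{AstalaIwaniecSaksman01}, \cite{IwaniecSbordone01}), each of them reduces to inverting an operator $I-\mu S$. Here $\mu$ is a multiplier with $|\mu|\leq k$, and $S=PH^{-1}$ for a contractive $P$. Since
$$ k(p^*-1)<1\iff p_-<p<p_+, $$
Theorem \ref{thmBurkholder} shows that the Neumann series $\sum_j(\mu S)^j$ converges on $\LL^p$ for these exponents, and that
\begin{equation}\label{eqNeumann}
\|(I-\mu S)^{-1}\|_{\LL^p\to\LL^p}\leq\frac1{1-k(p^*-1)}\qquad\text{for }p_-<p<p_+.
\end{equation}
Being given by the same series, the inverses for two such exponents agree on the intersection of the two spaces.

\subsection{Non-divergence form}
\begin{theorem}\label{thmNondivergence}
Let $d\geq1$, $T>0$, and $K>1$.

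i) Let $\sigma\colon\Omega_T\to[K^{-1},K]$ be measurable and let $p_-<p<p_+$. For every $f\in\LL^p(\Omega_T)$ there exists a unique $u\in\XX^p$ with $\partial_tu-\sigma\Delta u=f$, and
$$ \|\ggrad u\|_p\leq\frac{2(p^*-1)}{1-k(p^*-1)}\|f\|_p. $$

ii) There exists $\sigma\colon\Omega_T\to[K^{-1},K]$, smooth except at two points, such that for every $p\in(1,p_-]\cup[p_+,\infty)$ and every $C>0$ the estimate
\begin{equation}\label{eqApriori}
\|\ggrad u\|_p\leq C\|\partial_tu-\sigma\Delta u\|_p
\end{equation}
fails for some $u\in\DD$.
\end{theorem}
\begin{proof}
Let $P:=\partial_t+\Delta$, $S:=PH^{-1}$, and $\mu:=\frac{\sigma-1}{\sigma+1}$. Then $|\mu|\leq k$ and
$$ \partial_t-\sigma\Delta=\frac{1+\sigma}2(I-\mu S)H. $$
Existence and uniqueness in i) follow from \eqref{eqNeumann} and Theorem \ref{thmHeat}. The estimate follows because $\frac2{1+\sigma}\leq2$ and because $\|\ggrad u\|_p\leq(p^*-1)\|Hu\|_p$, by Theorem \ref{thmBurkholder} applied to $\ggrad$. For any $p$, the same factorisation shows that \eqref{eqApriori} holds on $\DD$ with some $C$ if, and only if, $I-\mu S$ is bounded below on $\LL^p$.

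For ii) choose disjoint open boxes $Q_j\Subset\Omega_{T/2}$ that shrink to a point $z_0\in\Omega_{T/2}$. Proposition \ref{propStaircase} provides $\phi_j\in\Ccinfty(Q_j)$ with $\|\Delta\phi_j\|_{p_+}\geq1$. For $t\leq T/2$ define
$$ \sigma:=\frac{1+\partial_t\phi_j}{1+\Delta\phi_j}\ \text{ in }Q_j,\qquad\sigma:=1\ \text{ elsewhere}, $$
and extend $\sigma$ to $\Omega_T$ so that $\mathcal{R}\sigma=\sigma$. This coefficient takes values in $[K^{-1},K]$, and it is smooth away from $z_0$ and its mirror image. Moreover,
\begin{equation}\label{eqPhiJ}
\partial_t\phi_j-\sigma\Delta\phi_j=(\sigma-1)\mathbf{1}_{Q_j}.
\end{equation}

Let $p\geq p_+$. The right-hand side of \eqref{eqPhiJ} has $\LL^p$ norm at most $K|Q_j|^{1/p}$, whereas $\|\Delta\phi_j\|_p\geq|Q_j|^{1/p-1/p_+}$ by H\"older's inequality. Since $|Q_j|\to0$, the estimate \eqref{eqApriori} fails.

Let $p\leq p_-$, and suppose that $I-\mu S$ is bounded below on $\LL^p$. For $f\in\LL^p\cap\LL^2$, the $\LL^2$ solution of $h=f+\mu Sh$ also lies in $\LL^p$, because $\mu$ has compact support and $p<2$. Thus $I-\mu S$ has dense range, and so is invertible on $\LL^p$. Its adjoint $I-S^*\mu$ is then invertible on $\LL^{p'}$. So is $I-\mu S^*$, with inverse $I+\mu(I-S^*\mu)^{-1}S^*$. By \eqref{eqAdjoint} we have $S^*=P^*(H^*)^{-1}=\mathcal{R}S\mathcal{R}$, and $\mu$ commutes with $\mathcal{R}$. Hence $I-\mu S$ is invertible on $\LL^{p'}$. As $p'\geq p_+$, this contradicts the previous paragraph.
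\end{proof}

\subsection{Divergence form}
We now consider maps $u$ with values in $\RR^n$. We assume that $A(t,x)$ is a measurable field of linear maps on $\RR^{n\times d}$ such that, almost everywhere,
\begin{equation}\label{eqEllipticity}
|Z|^2+|AZ|^2\leq\Big(K+\frac1K\Big)AZ\cdot Z\quad\text{for all }Z\in\RR^{n\times d}.
\end{equation}
For symmetric $A$ this means that the eigenvalues lie in $[K^{-1},K]$. In general it implies $|AZ|\leq K|Z|$, and it is equivalent to $|AZ-Z|\leq k|AZ+Z|$. Thus $A+I$ is invertible, and $\mu:=(A-I)(A+I)^{-1}$ has operator norm at most $k$.

\begin{theorem}\label{thmDivergence}
Let $d,n\geq1$, let $A$ satisfy \eqref{eqEllipticity} in $\Omega_T$, and let $p_-<p<p_+$. For every $G\in\LL^p(\Omega_T;\RR^{n\times d})$ the system
$$ \partial_tu-\Div(A\nabla u)=\Div G $$
with zero initial data has a unique solution such that $u,\nabla u\in\LL^p(\Omega_T)$, and
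$$ \|\nabla u\|_p\leq\frac{p^*}{1-k(p^*-1)}\|G\|_p. $$
Already for $d=n=1$ there is a coefficient for which unique solvability fails for every other $p\in(1,\infty)$.
\end{theorem}
\begin{proof}
Let $P:=H+2\nabla\Div$ and $S:=PH^{-1}$, and for the moment let $p\in(1,\infty)$ be arbitrary. The system reads $Hu=\Div h$, where $h=(A-I)\nabla u+G$. By uniqueness for the heat equation, its solutions are precisely the maps $u=\Div H^{-1}h$ for which $h\in\LL^p$ satisfies $h-G=(A-I)\nabla u$.

For $u$ of this form we have $2\nabla u=Sh-h$. Multiplying by the invertible map $I-\mu=2(A+I)^{-1}$, we may rewrite the condition on $h$ as $(I-\mu)(h-G)=\mu(Sh-h)$, that is,
\begin{equation}\label{eqBeltrami}
(I-\mu S)h=(I-\mu)G.
\end{equation}
Hence unique solvability for all $G$ is equivalent to invertibility of $I-\mu S$ on $\LL^p$.

For $p_-<p<p_+$ this holds by Lemma \ref{lemmaExamples} and \eqref{eqNeumann}. The estimate follows from $2\|\nabla u\|_p\leq p^*\|h\|_p$ and $|I-\mu|\leq2$. If $d=n=1$, then $P=\partial_t+\Delta$. With $A=\sigma$ from Theorem \ref{thmNondivergence} ii), the operator $I-\mu S$ is then not bounded below for any other $p$.
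\end{proof}

To reach the exponent $p_+$ itself we return to the integrand $M$.

\begin{lemma}\label{lemmaEndpoint}
Let $P$ be contractive, let $v\in\XX^2$, and suppose that $|Hv|\leq k|Pv|+\psi$ for some non-negative $\psi\in\LL^2$. Then $\rho:=|Hv|+|Pv|$ satisfies
$$ s^{p_+}|\{\rho>2s\}|\leq2K\int\psi\rho^{p_+-1}\quad\text{for all }s>0. $$
\end{lemma}
\begin{proof}
The assumption may be written as $(1+k)(|Pv|-|Hv|)\geq(1-k)\rho-2\psi$, and so it implies $|Pv|-|Hv|\geq\rho/K-2\psi$. Applying Proposition \ref{propWeakType} to $v/s$ and using \eqref{eqScaledM} we get
$$ \int(\rho-s)_+(\rho-Ks)\leq2K\int(\rho-s)_+\psi. $$
The function $\Phi(s):=\int(\rho-s)_+^2$ is bounded and of class $C^1$ on $(0,\infty)$, with $\Phi'(s)=-2\int(\rho-s)_+$. If $\gamma:=\frac2{K-1}=p_+-2$, then the left-hand side above equals $\Phi(s)+s\Phi'(s)/\gamma$. Consequently
$$ \big(s^\gamma\Phi(s)\big)'\leq2K\gamma s^{\gamma-1}\int(\rho-s)_+\psi. $$
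Integrating from $0$, and using $\int_0^\rho\gamma s^{\gamma-1}(\rho-s)\dd s\leq\rho^{\gamma+1}$, we arrive at $s^\gamma\Phi(s)\leq2K\int\psi\rho^{\gamma+1}$. Since $\Phi(s)\geq s^2|\{\rho>2s\}|$, the lemma follows.
\end{proof}

\begin{theorem}\label{thmHigherIntegrability}
Let $\Omega\subset\RR^{1+d}$ be open and let $A$ satisfy \eqref{eqEllipticity} in $\Omega$. Let $u$ be a distributional solution of $\partial_tu=\Div(A\nabla u)$ with $u,\nabla u\in\LL^q_{\loc}(\Omega)$ for some $q>p_-$. Then $\nabla u\in\LL^{p_+,\infty}_{\loc}(\Omega)$, that is,
$$ \sup_{s>0}s^{p_+}\big|\{z\in\Omega'\colon|\nabla u(z)|>s\}\big|<\infty\quad\text{for every }\Omega'\Subset\Omega. $$
In every dimension there is a scalar solution, with $q=2$ and $A=\sigma I$, for which $\nabla u\notin\LL^{p_+}_{\loc}$.
\end{theorem}
\begin{proof}
We may assume that $q<p_+$. Let $\chi\in\Ccinfty(\Omega)$. After a translation in time its support lies in some $\Omega_T$, and we set $A:=I$ outside $\Omega$. Then
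\begin{equation}\label{eqCutOff}
\partial_t(\chi u)-\Div\big(A\nabla(\chi u)\big)=e-\Div\big(A(u\otimes\nabla\chi)\big),
\end{equation}
where $e:=u\,\partial_t\chi-(A\nabla u)\nabla\chi\in\LL^q$.

Let $r<\infty$ satisfy $0\leq\frac1q-\frac1r<\frac1{d+2}$. By \eqref{eqCutOff}, $H(\chi u)$ is the sum of $e$ and the divergence of an $\LL^q$ field. Hence $\chi u\in\LL^r$ by \eqref{eqSmoothing}, and since $\chi$ is arbitrary, $u\in\LL^r_{\loc}$. Put $w:=H^{-1}e$ and $\tilde u:=\chi u-w$. Then $\nabla w\in\LL^q\cap\LL^r$, and $\tilde u$ is the $\LL^q$ solution from Theorem \ref{thmDivergence} for the datum
$$ G:=(A-I)\nabla w-A(u\otimes\nabla\chi)\in\LL^q\cap\LL^r. $$
If $r<p_+$, then the solution $h$ of \eqref{eqBeltrami} belongs to $\LL^r$ as well. Thus $\nabla\tilde u\in\LL^r$, and $\nabla u\in\LL^r_{\loc}$. Any exponent below $p_+$ is reached after finitely many such steps, so $u,\nabla u\in\LL^r_{\loc}$ for all $r<p_+$.

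With this information, \eqref{eqSmoothing} shows that there is $\delta>0$ such that $G$ and $\nabla w$ belong to $\LL^r$ for all $r\in[2,p_++\delta]$. Therefore $\rho:=|h|+|Sh|$ belongs to $\LL^r$ for all $r\in[2,p_+)$. By \eqref{eqBeltrami}, Lemma \ref{lemmaEndpoint} applies to $v:=H^{-1}h$ with $\psi:=2|G|$. If $r$ is slightly larger than $p_+$, then $(p_+-1)r'\in(2,p_+)$, so $\int\psi\rho^{p_+-1}$ is finite by H\"older's inequality. Thus $\rho\in\LL^{p_+,\infty}$. Since $|\nabla(\chi u)|\leq\rho/2+|\nabla w|$, the first assertion is proven.

For the example let $d=1$, and take $\sigma$ and $\phi_j$ from the proof of Theorem \ref{thmNondivergence}. By \eqref{eqPhiJ} and part i) of that theorem, $\phi:=\sum_j\phi_j$ converges in $\XX^2$. In $\Omega_{T/2}$ we have $1+\partial_t\phi=\sigma(1+\partial_x^2\phi)$, so $u:=x+\partial_x\phi$ solves $\partial_tu=\partial_x(\sigma\partial_xu)$ there. Its gradient $1+\partial_x^2\phi$ is locally square integrable, but it is not in $\LL^{p_+}$ on any neighbourhood of $z_0$. For $d\geq2$ we let $u$ and $\sigma$ be independent of the remaining variables.
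\end{proof}

\subsection{The Alexandrov maximum principle}
In this last part $d=1$. We let $Q:=(0,1)\times(-1,1)$ and denote by $\partial'Q$ its parabolic boundary. The estimate below was proven by Krylov \cite{Krylov76} for $p=2$. The optimal exponent for elliptic equations in the plane, which was the subject of Pucci's conjecture, was found by Astala, Iwaniec, and Martin in \cite{AstalaIwaniecMartin06}.

\begin{theorem}\label{thmAlexandrov}
Let $K>1$ and $p\in(1,\infty)$. There exists a constant $C=C(K,p)$ such that
\begin{equation}\label{eqAlexandrov}
\sup_Qu\leq\sup_{\partial'Q}u+C\big\|(\partial_tu-\sigma\partial_x^2u)_+\big\|_{\LL^p(Q)}
\end{equation}
for all $u\in C^2(\overline Q)$ and all measurable $\sigma\colon Q\to[K^{-1},K]$ if, and only if,
$$ p>\max\Big\{\frac32,\frac{2K}{K+1}\Big\}. $$
\end{theorem}
\begin{proof}
If \eqref{eqAlexandrov} holds for one exponent, then by H\"older's inequality it holds for all larger ones. It is therefore enough to prove it for $\max\{3/2,p_-\}<p\leq2$, and to disprove it for $p=3/2$ and for $p=p_-$.

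For the first task fix $u$. Extending $\sigma$ by $1$, mollifying, and using dominated convergence, we may assume that $\sigma$ is smooth on $\RR^2$. Let $f\in\Ccinfty(\RR^2)$ be non-negative with $f\geq\partial_tu-\sigma\partial_x^2u$ in $Q$. Let $w\in\XX^p$ solve $\partial_tw-\sigma\partial_x^2w=f$ in $\Omega_1$. Since $p'<3$ we have $\Gamma\in\LL^{p'}(\Omega_1)$. Hence $w=\Gamma*Hw$ is continuous up to the boundary, vanishes at $t=0$, and satisfies
$$ \|w\|_\infty\leq\|\Gamma\|_{p'}\|Hw\|_p\leq C(K,p)\|f\|_p $$
by Theorem \ref{thmNondivergence}. By interior regularity $w$ is smooth in $\Omega_1$. The classical maximum principle gives first $w\geq0$, and then $u-w\leq\sup_{\partial'Q}u$ in $Q$. Taking the infimum over $f$ we obtain \eqref{eqAlexandrov}.

For $p=3/2$ the estimate fails already when $\sigma=1$. Let $\psi\in\Ccinfty((-1,1)^2)$ equal $1$ near $[-\frac14,\frac14]\times[-\frac12,\frac12]$, and put $\psi_j(t,x):=\psi(4^j(t-\frac12),2^jx)$ for $j\geq1$. The functions $H\psi_j$ have disjoint supports and equal $\LL^{3/2}$ norms. Thus $u:=\sum_{j=1}^J\psi_j\in\Ccinfty(Q)$ satisfies $u(\frac12,0)=J$, whereas $\|Hu\|_{\LL^{3/2}(Q)}$ is a constant multiple of $J^{2/3}$.

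Finally, suppose that \eqref{eqAlexandrov} holds for $p=p_-$. Fix a box $Q'\Subset Q$ and a function $\chi\in\Ccinfty(Q)$ equal to $1$ on $Q'$. After reversing time, Proposition \ref{propStaircase} provides $\phi\in\Ccinfty(Q')$, with $\|\partial_x^2\phi\|_{\LL^{p_+}(Q)}$ arbitrarily large, such that $\sigma:=(1-\partial_t\phi)/(1+\partial_x^2\phi)$ is smooth and takes values in $[K^{-1},K]$. The function $g:=\chi+\partial_x^2\phi$ satisfies $\sigma g=\chi-\partial_t\phi$ throughout $Q$.

Given $f\in\Ccinfty(Q)$, let $u\in C^\infty(\overline Q)$ solve $\partial_tu-\sigma\partial_x^2u=f$ with $u=0$ on $\partial'Q$. Integration by parts gives
$$ \int_Qgf=\int_Q\chi Hu+\int_Q\big(\partial_x^2\phi\,\partial_tu+\partial_t\phi\,\partial_x^2u\big)=\int_Qu\,H^*\chi. $$
Applying \eqref{eqAlexandrov} to $u$ and $-u$, we bound the last integral by $C\|H^*\chi\|_{\LL^1(Q)}\|f\|_{\LL^{p_-}(Q)}$. By duality $\|g\|_{\LL^{p_+}(Q)}$ is bounded independently of $\phi$, which is a contradiction.
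\end{proof}

\end{document}
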